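\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\ot}{\otimes}

\begin{document}

\title{General Cayley-type identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Capelli's identity diagonalizes the operator $\det(\partial)\det(X)$, and Cayley's formula for $\det(\partial)\det(X)^{s+1}$ gives one of its eigenvalues. Every relative invariant $f$ of a prehomogeneous vector space of a reductive group satisfies a Cayley-type identity $f^*(\partial)f^{s+1}=b(s)f^s$. In general there is no Capelli identity behind it, and Sato's polynomial $b(s)$ has been found one space or one family at a time.

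We prove a single formula for $b(s)$ that holds for all these spaces. Its only inputs are the weights of the representation, the roots of the group and the character of $f$. It expresses the multiplicity of each zero of $b(s)$ as a finite signed count of lattice points. The same formula gives the determinant of the Capelli operator $f^*(\partial)f^{\,}$, twisted by $f^s$, on the covariants of any highest weight. The proof is arithmetic: we factor the values of $b(s)$ into primes by means of the Jantzen sum formula.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=(x_{ij})$ be a generic $n\times n$ matrix and let $D=(\partial/\partial x_{ij})$. Capelli \cite{Ca} proved that
\begin{equation*}
\det\big(XD^t+\mathrm{diag}(n-1,\ldots,1,0)\big)=\det X\det D .
\end{equation*}
The left side comes from the center of $U(\mathfrak{gl}(n))$, so this is also an eigenvalue formula. It shows that $\det D\det X$ acts on the polynomials of highest weight $\mu$ by the scalar $\prod_i(\mu_i+n-i+1)$. The case $\mu=(s,\ldots,s)$ is the Cayley identity
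\begin{equation*}
\det D\,(\det X)^{s+1}=(s+1)(s+2)\cdots(s+n)(\det X)^s .
\end{equation*}

Turnbull \cite{Tu} found the analogue of Capelli's identity for symmetric matrices, and Howe--Umeda \cite{HU} and Kostant--Sahi \cite{KS} found it for antisymmetric ones. Williamson \cite{Wi} and Okounkov \cite{Ok} treated immanants. Jing, Liu and Zhang \cite{JLZ} recently unified many of these results and proved a conjecture of Caracciolo, Sokal and Sportiello \cite{CSS1}. The companion Cayley identities are studied in \cite{HU,CSS2}.

Cayley identities exist much more widely than Capelli identities do. Suppose that a reductive group $G$ has a dense orbit on a vector space $V$. Let $f$ be a relative invariant and $f^*$ the dual relative invariant. Sato \cite{Sa} showed that
\begin{equation}\label{e:cayley}
f^*(\partial)f^{s+1}=b(s)f^s
\end{equation}
for a polynomial $b(s)$ of degree $\deg f$. This \emph{$b$-function} is, up to a scalar, the Bernstein--Sato polynomial of $f$ \cite{Gy1}, and it governs the gamma factors of the zeta functions attached to $V$. Computing it has been a basic problem of the theory. The irreducible regular spaces were treated case by case through microlocal analysis \cite{SKKO,Ki}. Further families were reached by structure theorems and decomposition formulas \cite{Uk,SS}, and by reflection functors and slices \cite{Lo1,Lo2}. The action of $f^*(\partial)$ on covariants is known mainly in multiplicity-free situations, where it is used to describe Hodge-theoretic filtrations \cite{LY}. To our knowledge, no formula covering all $(G,V,f)$ was known.

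We give such a formula. Let $\om_1,\ldots,\om_N$ be the weights of the coordinates on $V$, let $\chi$ be the weight of $f$, and let $\Phi$ be the root system of $G$. Define integers $\Theta(\nu)$ and $E_k(\nu)$ by
\begin{equation*}
\sum_\nu\Theta(\nu)e^\nu=\frac{(e^{-\chi}-1)\prod_{\al>0}(1-e^{-\al})}{\prod_i(1-e^{\om_i})},
\end{equation*}
\begin{equation}\label{e:E}
E_k(\nu)=\sum_{i=1}^N\Theta(\nu-k\om_i)-\sum_{\al\in\Phi}\Theta(\nu-k\al).
\end{equation}
With $f$ and $f^*$ suitably scaled, Theorem \ref{t:cayley} states that for all integers $s\ge0$
\begin{equation}\label{e:main}
b(s)=u_s\prod_{k\ge1}k^{E_k(s\chi)},
\end{equation}
where the rational number $u_s$ involves only primes below an explicit bound independent of $s$. This determines the polynomial $b(s)$ up to a constant. Theorem \ref{t:roots} then removes the primes from the statement: it gives the multiplicity of every zero as a finite signed count of lattice points. We assume nothing about regularity, irreducibility, multiplicities or the number of orbits. For example, all quivers without oriented cycles are covered, wild ones included.

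Both theorems also extend the eigenvalue form of Capelli's identity. They compute the determinant of $f^*(\partial)f$, twisted by $f^s$, on the covariants of any highest weight. In the multiplicity-free case this is the eigenvalue itself. In general the operator is not scalar (Example \ref{x:cubic}), and we obtain its determinant but not its individual eigenvalues.

The method is to work over $\ZZ$. The number $b(0)\cdots b(s-1)$ is the pairing of $f^{*s}$ with $f^s$. This pairing is diagonal on monomials, and Jantzen's sum formula measures what changes when one passes from monomials to highest weight vectors. Such uses of the sum formula are familiar for Specht and tilting modules; see \cite{JM,An,AK}. What makes it effective here is an observation of Andersen and Jantzen \cite{AJ}: for a fixed large prime, the symmetric powers of $V$ have good filtrations in \emph{all} degrees. Connections of other kinds are known between $b$-functions and contravariant forms \cite{Gy2}, and between $b$-functions and reduction modulo $p$ \cite{MTW}.

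Section \ref{s:det} proves a determinant formula for an arbitrary representation. Section \ref{s:cayley} derives the Capelli and Cayley identities from it and works out two examples. Section \ref{s:zeros} determines the zeros.

\section{General determinant formula}\label{s:det}

This section computes the determinant of the pairing between highest weight polynomials and lowest weight differential operators. No dense orbit is needed yet.

Let $G$ be a connected complex reductive group, with its split model over $\ZZ$. Fix a split maximal torus $T$ and a system of positive roots in $\Phi$. Write $\Lambda$ for the character lattice of $T$, $W$ for the Weyl group, and $\rho$ for half the sum of the positive roots. Put
\[
w\cdot\nu=w(\nu+\rho)-\rho,\qquad h_\al(\nu)=\langle\nu+\rho,\al^\vee\rangle .
\]

Let $V$ be a finite-dimensional rational representation, and choose a $G$-stable lattice in it. The dual lattice has a basis $x_1,\ldots,x_N$ of weight vectors, with weights $\om_1,\ldots,\om_N$. We assume throughout that \emph{some central cocharacter of $G$ is positive on every $\om_i$}. This can always be arranged by adjoining the scalars to $G$. The group acts on
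\[
S=\ZZ[x_1,\ldots,x_N]\quad\text{and}\quad S'=\ZZ[\partial_1,\ldots,\partial_N],
\]
and preserves the pairing $\langle Q,g\rangle=(Q(\partial)g)(0)$.

Let $P(\nu)$ be the number of monomials of weight $\nu$ in $S$. It is finite by our assumption. Set
\begin{equation}\label{e:M}
M(\nu)=\sum_{w\in W}\sgn(w)P(\nu+\rho-w\rho).
\end{equation}
By Weyl's character formula, $M(\nu)$ is the multiplicity in $\CC[V]$ of the irreducible module of highest weight $\nu$ when $\nu$ is dominant. For every $\nu$ we have
\begin{equation}\label{e:anti}
M(w\cdot\nu)=\sgn(w)M(\nu).
\end{equation}
In particular $M(\nu)=0$ if $\nu+\rho$ is singular.

Let $\mathcal C$ be the cone spanned by the $\om_i$. If $\tau$ is a root or one of the $\om_i$, our assumption gives $-\tau\notin\mathcal C$. Hence
\begin{equation}\label{e:sep}
\text{some linear form is nonnegative on $\mathcal C$ and positive on $\tau$.}
\end{equation}
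It follows that $M(\nu-k\tau)=0$ for large $k$, so all products over $k$ below are finite.

We use \cite{Ja} as a reference for modular representations. Let $\Delta(\la)\subset\nabla(\la)$ be the Weyl and dual Weyl lattices of highest weight $\la$, normalized to have the same $\la$-weight space. A \emph{good filtration} is one whose quotients are dual Weyl modules. Call a prime $p$ \emph{admissible} if every homogeneous component of $S/pS$ and of $S'/pS'$ has a good filtration. For nonzero rational numbers, write $a\doteq a'$ if $v_p(a)=v_p(a')$ for every admissible $p$.

\begin{lemma}[cf.\ \cite{AJ}]\label{l:adm}
A prime $p$ is admissible as soon as
\[
p\ge\langle\rho,\al^\vee\rangle+\sum_i\max(0,\langle\om_i,\al^\vee\rangle)\quad\text{for all }\al>0 .
\]
\end{lemma}

\begin{proof}
Let $L$ be the reduction modulo $p$ of the chosen lattice or of its dual. Since $\sum_i\langle\om_i,\al^\vee\rangle=0$, every dominant weight $\la$ of $\bigwedge^jL$ satisfies $h_\al(\la)\le p$ for all $\al>0$. The dual Weyl modules with such highest weights are simple \cite[II.5.6]{Ja}. So a composition series of $\bigwedge^jL$ is a good filtration.

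For $m\ge1$ consider the exact Koszul complex
\[
0\to\textstyle\bigwedge^mL\to\bigwedge^{m-1}L\ot L\to\cdots\to L\ot\mathrm{Sym}^{m-1}L\to\mathrm{Sym}^mL\to0 .
\]
Tensor products of modules with good filtrations have good filtrations \cite{Ma}. So does the cokernel of an injection between two such modules \cite[II.4.17]{Ja}. By induction on $m$, all terms before the last have good filtrations. Taking cokernels from left to right shows that the last term has one too.
\end{proof}

For dominant $\mu$, let $U_\mu\subset S$ be the lattice of highest weight vectors of weight $\mu$. Let $U'_\mu\subset S'$ be the lattice of lowest weight vectors of weight $-\mu$. Both have rank $M(\mu)$, and the pairing between them is nondegenerate over $\QQ$. Denote by $d_\mu$ the absolute value of its determinant in $\ZZ$-bases, with $d_\mu=1$ if $M(\mu)=0$.

\begin{theorem}\label{t:det}
For every dominant weight $\mu$,
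\begin{equation}\label{e:det}
d_\mu\doteq\prod_{i=1}^N\prod_{k\ge1}k^{M(\mu-k\om_i)}\;
\prod_{\al>0}\prod_{k\ge1}\Big(\frac{k+h_\al(\mu)}{k}\Big)^{M(\mu+k\al)} .
\end{equation}
\end{theorem}

\begin{proof}
Fix an admissible prime $p$ and extend scalars to $\ZZ_{(p)}$. For $T$-stable lattices $L\subset L'$ in the same rational vector space, put
\[
[L':L]=\sum_\nu \mathrm{length}(L'_\nu/L_\nu)\,e^\nu .
\]
This is additive in chains of lattices. Let $\ch_\la$ be the Weyl character, extended to all weights by $\ch_{w\cdot\la}=\sgn(w)\ch_\la$. Jantzen's sum formula \cite[II.8.16, II.8.19]{Ja} says that
\begin{equation}\label{e:jantzen}
J(\la):=[\nabla(\la):\Delta(\la)]=-\sum_{\al>0}\ \sum_{0<k<h_\al(\la)}v_p(k)\,\ch_{\la-k\al}.
\end{equation}

\emph{Step 1.} For a $G$-lattice $L$ of finite rank, let $U_\la(L)=\mathrm{Hom}_G(\Delta(\la),L)$ be its lattice of highest weight vectors of weight $\la$. These vectors generate the sublattice
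\[
L^\flat=\bigoplus_\la\Delta(\la)\ot U_\la(L).
\]
We claim that if $L/pL$ has a good filtration, then
\begin{equation}\label{e:flat}
[L:L^\flat]=\sum_\la \mathrm{rank}\,U_\la(L)\cdot J(\la).
\end{equation}
By \cite[II.B.9]{Ja}, $L$ itself has a good filtration, and $\mathrm{Ext}^1_G(\Delta(\la),-)$ vanishes on lattices with a good filtration. So each $U_\la$, and hence $L\mapsto L^\flat$, preserves short exact sequences of such lattices. Both sides of \eqref{e:flat} are therefore additive along the filtration. They agree for $L=\nabla(\la)$, since then $L^\flat=\Delta(\la)$. This proves the claim.

\emph{Step 2.} We apply this degree by degree. Write $L^\vee\subset S\ot\QQ$ for the graded dual of a lattice $L\subset S'\ot\QQ$. The lattice $\Gamma=(S')^\vee$ has the basis $\prod_ix_i^{a_i}/a_i!$, and there is a chain
\[
S^\flat\subset S\subset\Gamma\subset(S'^{\,\flat})^\vee .
\]
Put $\mathcal J=\sum_\la M(\la)J(\la)$, the sum being over dominant weights. By \eqref{e:flat}, $[S:S^\flat]=\mathcal J$. The dual of the inclusion $\Delta(-w_0\la)\subset\nabla(-w_0\la)$ is $\Delta(\la)\subset\nabla(\la)$, where $w_0$ is the longest element of $W$. So \eqref{e:flat} for $S'$ gives $[(S'^{\,\flat})^\vee:\Gamma]=\mathcal J$ as well.

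On the other hand, we can compare the two ends of the chain directly. We have
\[
S^\flat=\bigoplus_\la\Delta(\la)\ot U_\la,\qquad
(S'^{\,\flat})^\vee=\bigoplus_\la\nabla(\la)\ot (U'_\la)^\vee ,
\]
where $(U'_\la)^\vee\subset U_\la\ot\QQ$ is the lattice dual to $U_\la'$. The quotient $(U'_\la)^\vee/U_\la$ has length $v_p(d_\la)$. Hence
\[
[(S'^{\,\flat})^\vee:S^\flat]=\mathcal J+\sum_\la v_p(d_\la)\ch_\la .
\]
The two computations give
\begin{equation}\label{e:key}
\sum_\la v_p(d_\la)\,\ch_\la=[\Gamma:S]+\mathcal J .
\end{equation}

\emph{Step 3.} We extract the coefficient of $\ch_\mu$. That is, we multiply by $\prod_{\al>0}(1-e^{-\al})$ and take the coefficient of $e^\mu$. Since $v_p(a_i!)=\sum_{k=1}^{a_i}v_p(k)$,
\[
[\Gamma:S]=\Big(\sum_\nu P(\nu)e^\nu\Big)\sum_i\sum_{k\ge1}v_p(k)e^{k\om_i}.
\]
This contributes $\sum_{i,k}v_p(k)M(\mu-k\om_i)$.

By \eqref{e:jantzen}, the contribution of $\mathcal J$ is the sum of $-v_p(k)\sgn(w)M(\la)$ over all $(k,\la,\al,w)$ with $\la$ dominant and
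\[
\al>0,\qquad 0<k<h_\al(\la),\qquad w\cdot(\la-k\al)=\mu .
\]
Put $\beta=w\al$, so that $w\cdot\la=\mu+k\beta$. For fixed $k$, the triples $(\la,\al,w)$ correspond bijectively to the roots $\beta$ for which $\mu+k\beta+\rho$ is regular and $h_\beta(\mu+k\beta)>k$. The last inequality means $k+h_\beta(\mu)>0$. By \eqref{e:anti}, $\sgn(w)M(\la)=M(\mu+k\beta)$, and the singular weights contribute zero. So $\mathcal J$ contributes
\begin{equation}\label{e:rootpart}
-\sum_{\al>0}\Big(\sum_{k\ge1}v_p(k)M(\mu+k\al)+\sum_{k>h_\al(\mu)}v_p(k)M(\mu-k\al)\Big).
\end{equation}
Finally, the reflection in $\al$ gives $M(\mu-k\al)=-M(\mu+(k-h_\al(\mu))\al)$. Substituting this proves \eqref{e:det} at $p$.
\end{proof}

\begin{remark}\label{r:quiver}
Let $V$ be the space of representations of a quiver without oriented cycles, with dimension vector $\gamma$, and let $G=\prod_aGL(\gamma_a)$. For the standard lattice, $S$ and $S'$ have good filtrations in every characteristic. This follows from the Cauchy filtration \cite{ABW} and \cite{Ma}. In this case all primes are admissible, and $\doteq$ means equality up to sign.
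\end{remark}

\section{Generalized Capelli and Cayley identities}\label{s:cayley}

We now apply Theorem \ref{t:det} to relative invariants. Let $f\in S$ and $f^*\in S'$ be nonconstant relative invariants of weights $\chi$ and $-\chi$. We take them to be \emph{primitive}, meaning that the coefficients of each have no common divisor. The \emph{Capelli operator} $f^*(\partial)f$ commutes with $G$, so it preserves each $U_\mu$. Put
\[
\Theta(\nu)=M(\nu+\chi)-M(\nu),
\]
and define $E_k$ by \eqref{e:E}. Since $\chi$ is fixed by $W$, the function $\Theta$ also satisfies \eqref{e:anti}.

\begin{theorem}\label{t:capelli}
Let $\mu$ be dominant. Suppose that $\Theta(\mu)=0$, and that $\Theta(\mu-k\al)=0$ whenever $\al>0$ and $0<k<h_\al(\mu)$. Then
\begin{equation}\label{e:capelli}
\det\big(f^*(\partial)f\,\big|\,U_\mu\big)\doteq\prod_{k\ge1}k^{E_k(\mu)} .
\end{equation}
\end{theorem}

\begin{proof}
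The lattices $fU_\mu\subset U_{\mu+\chi}$ have the same rank. By Gauss's lemma, a rational polynomial whose product with $f$ lies in $S$ is itself in $S$. Hence $fU_\mu=U_{\mu+\chi}$, and likewise $f^*U'_\mu=U'_{\mu+\chi}$. Since
\[
\langle f^*Q,fg\rangle=\langle Q,f^*(\partial)(fg)\rangle,
\]
the determinant in \eqref{e:capelli} equals $\pm d_{\mu+\chi}/d_\mu$.

Now use Theorem \ref{t:det}, with its second product written in the form \eqref{e:rootpart}. We have $h_\al(\mu+\chi)=h_\al(\mu)$, so taking the quotient replaces $M$ by $\Theta$. The restriction $k>h_\al(\mu)$ can then be dropped. Indeed, the terms with $k<h_\al(\mu)$ vanish by hypothesis, and $\Theta(\mu-h_\al(\mu)\al)=-\Theta(\mu)=0$.
\end{proof}

From now on $G$ has a dense orbit on $V$. A relative invariant is then determined by its weight up to a scalar. In particular it is homogeneous, so adjoining the scalars to $G$ loses none of them. Any nonconstant polynomial relative invariant can be scaled to a primitive $f\in S$. By duality there is then a primitive $f^*$ of the opposite weight.

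For dominant $\mu$, let $\mathcal U_\mu$ be the space of highest weight vectors of weight $\mu$ in $\QQ[x_1,\ldots,x_N][1/f]$. It is finite-dimensional, because restriction to the dense orbit embeds $\CC[V][1/f]$ in $\CC[G]$. Therefore
\begin{equation}\label{e:stable}
f^s\,\mathcal U_\mu=U_{\mu+s\chi}\ot\QQ\quad\text{for all large integers }s .
\end{equation}
For $g\in\mathcal U_\mu$, the expression
\[
B_\mu(s)g=f^{-s}f^*(\partial)(f^{s+1}g)
\]
is polynomial in $s$ and lies in $\mathcal U_\mu$ for every integer $s$. So $B_\mu(s)$ is a matrix over $\QQ[s]$, and we define
\[
b_\mu(s)=\det B_\mu(s).
\]
Then $b_{\mu+\chi}(s)=b_\mu(s+1)$, and $b_0$ is the polynomial $b$ of \eqref{e:cayley}. Letting $\mu$ run over the weights of the other relative invariants gives Sato's $b$-functions of several variables.

\begin{theorem}\label{t:cayley}
Suppose that $G$ has a dense orbit on $V$. For every dominant $\mu$ and all sufficiently large integers $s$,
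\begin{equation}\label{e:bmu}
b_\mu(s)\doteq\prod_{k\ge1}k^{E_k(\mu+s\chi)} .
\end{equation}
If $\mu$ is the weight of a polynomial relative invariant, in particular if $\mu=0$, this holds for all integers $s\ge0$.

Moreover, suppose that $r\in\QQ(s)$ has the same $p$-adic valuation as the right side of \eqref{e:bmu} for all large integers $s$ and all $p$ outside a fixed finite set. Then $r$ is a constant multiple of $b_\mu$.
\end{theorem}

\begin{proof}
By \eqref{e:stable} and \eqref{e:anti}, for each fixed weight $\nu$ we have $\Theta(\nu+s\chi)=0$ when $s$ is large. So Theorem \ref{t:capelli} applies to $\mu+s\chi$ for large $s$. By \eqref{e:stable}, the determinant there is $b_\mu(s)$.

Let $\mu$ be the weight of a polynomial relative invariant, and let $s\ge0$. Then both sides of \eqref{e:stable} are the same line, and $\Theta(\mu+s\chi)=0$. Put $h=h_\al(\mu+s\chi)=\langle\rho,\al^\vee\rangle$. For $0<k<h$, a $W$-invariant norm satisfies
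\[
|\rho-k\al|^2=|\rho|^2-k(h-k)|\al|^2<|\rho|^2 .
\]
A regular element of $\rho+\Lambda$ is conjugate to $\la+\rho$ with $\la$ dominant, so its norm is at least $|\rho|$. Thus $\rho-k\al$ is singular. Since $\mu+s\chi$ is orthogonal to the coroots, $\Theta(\mu+s\chi-k\al)=0$. Theorem \ref{t:capelli} therefore applies for every $s\ge0$.

For the last assertion, write $r/b_\mu=g_1/g_2$ with coprime integer polynomials. Suppose one of them is nonconstant. Then infinitely many primes divide its values, and each of them does so at arbitrarily large $s$. Only finitely many primes can divide $g_1(s)$ and $g_2(s)$ at the same integer $s$. This contradicts the hypothesis on $r$, because almost all primes are admissible.
\end{proof}

\begin{example}
Let $G=GL(n)$ act on $n\times n$ matrices so that $x_{ij}$ has weight $\epsilon_i$, and let $f=\det X$. For a weight $\nu$ put
\[
\ell_i=\nu_i+n-i,\qquad \delta(\ell)=\prod_{i<j}\frac{\ell_i-\ell_j}{j-i}.
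\]
By Cauchy's formula, $M(\nu)=\delta(\ell)$ if all $\ell_i\ge0$, and $M(\nu)=0$ otherwise. So Theorem \ref{t:capelli} applies to every partition $\nu$.

We have $\sum_j\delta(\ell+k\epsilon_j)=n\delta(\ell)$, because both sides are antisymmetric polynomials of degree $\binom n2$ with the same top part. Hence, for a partition $\nu$,
\[
nM(\nu-k\epsilon_i)-\sum_{j=1}^nM(\nu-k\epsilon_i+k\epsilon_j)=
\begin{cases}0,&\ell_i\ge k,\\-M(\nu),&\ell_i<k.\end{cases}
\]
Sum over $i$ and subtract the result from the same sum for $\nu+\chi$. This gives $E_k(\nu)=M(\nu)\cdot\#\{i:\ell_i+1=k\}$. The product in \eqref{e:capelli} is then $\prod_i(\nu_i+n-i+1)^{M(\nu)}$, in agreement with Capelli's identity.
\end{example}

\begin{example}\label{x:cubic}
Let $G=GL(2)$ act on binary cubics, and let $f$ be the discriminant. The weights are $(3,0),(2,1),(1,2),(0,3)$, and $\chi=(6,6)$. Let $\nu$ be dominant with $\nu_1+\nu_2=3m$. By the Cayley--Sylvester formula, $M(\nu)$ is the coefficient of $q^{\nu_2}$ in
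\[
\frac1{(1-q^2)(1-q^3)}-\frac{q^{m+1}}{(1-q)(1-q^2)} .
\]
Put $\Sigma=\{0,2,3,4,\ldots\}$, and let brackets denote truth values. Then
\[
\Theta(\nu)=[\nu_2+6\in\Sigma]-[\nu_2-m+1\ge0].
\]

Fix a dominant $\mu$ with $3\mid\mu_1+\mu_2$, take $s$ large, and set
\[
h=\mu_1-\mu_2+1,\qquad y=6s+6+\mu_2,\qquad z=2s+1+\tfrac13(2\mu_2-\mu_1).
\]
In $E_k(\mu+s\chi)$, the terms coming from $(0,3)$, $(1,2)$ and the root $(-1,1)$ involve only dominant weights. They add up to
\[
\Xi_k(y,z)=[y-3k\in\Sigma]+[y-2k\in\Sigma]-[y-k\in\Sigma]-[2k\le z].
\]
The other three terms add up to $-\Xi_k(y+h,z+h)$. For $k>h$ this follows from \eqref{e:anti}, and for $k\le h$ both expressions vanish.

Put $\kappa(j)=j^{\,1-[2\mid j]-[3\mid j]}$. We may ignore powers of $2$ and $3$, so Theorem \ref{t:cayley} gives
\[
b_\mu(s)=\mathrm{const}\cdot\frac{\kappa(y-1)}{\kappa(y+h-1)}\prod_{j=y+1}^{y+h}\kappa(j)\prod_{\substack{z<j\le z+h\\ j\text{ even}}}j .
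\]
For $\mu=0$ this is Shintani's polynomial $(s+1)^2(6s+5)(6s+7)$ \cite{Sh}. For $\mu=(6,0)$, where $\dim\mathcal U_\mu=2$, it is
\[
s(s+1)(s+2)(s+3)(6s+5)(6s+7)(6s+11)(6s+13).
\]
This is not a constant times a square, so $B_\mu(s)$ is not scalar. Thus $f^*(\partial)f$ does not come from the center of $U(\mathfrak{gl}(2))$, and no Capelli identity of the classical kind exists here.
\end{example}

\section{Zeros of the $b$-functions}\label{s:zeros}

In this section we turn Theorem \ref{t:cayley} into a factorization of $b_\mu(s)$ into linear factors. We keep the assumption of a dense orbit.

For $\xi\in\Lambda\ot\QQ$ and $a\in\ZZ^N$, put
\[
\varepsilon_\xi(a)=\sum_I(-1)^{|I|}.
\]
Here $I$ runs over the subsets of $\{i:a_i<0\}$ such that $\xi$ is a nonnegative linear combination of the $\om_i$ with $i\notin I$. Define
\begin{equation}\label{e:Pxi}
P_\xi(\nu)=\sum_{\substack{a\in\ZZ^N\\ a_1\om_1+\cdots+a_N\om_N=\nu}}\varepsilon_\xi(a).
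\end{equation}
Lemma \ref{l:ray} shows that only finitely many terms are nonzero. Note that $P_0=P$, and that $P_\xi=0$ if $\xi\notin\mathcal C$. Finally, form $\Theta_\xi$ from $P_\xi$ as $\Theta$ was formed from $P$:
\[
\Theta_\xi(\nu)=\sum_{w\in W}\sgn(w)\big(P_\xi(\nu+\chi+\rho-w\rho)-P_\xi(\nu+\rho-w\rho)\big).
\]

\begin{theorem}\label{t:roots}
Let $\mu$ be dominant. All zeros of $b_\mu$ are rational. For every rational $c>0$, the multiplicity of $-c$ as a zero of $b_\mu$ is the finite sum
\begin{equation}\label{e:mult}
\sum_{k\ge1}\Big(\sum_{i=1}^N\Theta_{c\chi-k\om_i}(\mu-k\om_i)-\sum_{\al\in\Phi}\Theta_{c\chi-k\al}(\mu-k\al)\Big).
\end{equation}
\end{theorem}

Since $b_{\mu+\chi}(s)=b_\mu(s+1)$, this gives the order of $b_\mu$ at every point. For $\mu=0$, rationality is also a case of Kashiwara's theorem \cite{Ka}, which shows in addition that the zeros are negative.

The formula also says which $c$ need to be tested. Let $\Lambda_V$ be the rational span of the $\om_i$. For each hyperplane of $\Lambda_V$ spanned by some of the $\om_i$, choose a cocharacter of $T$ whose kernel in $\Lambda_V$ is that hyperplane. Let $\mathcal B$ be the resulting finite set of cocharacters.

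\begin{corollary}\label{c:den}
Every zero of $b_\mu$ lies in $\langle\chi,\eta\rangle^{-1}\ZZ$ for some $\eta\in\mathcal B$ with $\langle\chi,\eta\rangle\ne0$.
\end{corollary}

The two proofs occupy the rest of the section.

\subsection{Counting monomials along a ray}
The next lemma is a form of the standard computation of Euler characteristics on toric varieties.

\begin{lemma}\label{l:ray}
Let $\xi\in\Lambda\ot\QQ$ and $\nu\in\Lambda$. The sum \eqref{e:Pxi} has finitely many nonzero terms. There are an integer $t_0>0$ with $t_0\xi\in\Lambda$ and a polynomial $H$ such that
\[
P(\nu+t\xi)=H(t)\quad\text{for all large }t\in t_0\ZZ,\qquad H(0)=P_\xi(\nu).
\]
\end{lemma}

\begin{proof}
Choose $t_0$ with $t_0\xi\in\Lambda$. Adjoin to $\CC[V]$ a variable $y$ of weight $-t_0\xi$, and grade by the degree in $y$. Let $A$ and $F$ be the parts of $\CC[V][y]$ of weights $0$ and $\nu$. By the finiteness theorem for torus invariants, $A$ is a finitely generated algebra and $F$ is a finitely generated $A$-module. Also $A_0=\CC$. After replacing $t_0$ by a multiple, we may assume that $A$ is generated by $A_1$.

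We have $\dim F_j=P(\nu+jt_0\xi)$. For large $j$ this is the Hilbert polynomial of $F$. Its value at zero is the Euler characteristic of the coherent sheaf $\widetilde F$ on $\mathrm{Proj}\,A$.

Let $\mathcal A$ be the finite set of monomials in $A_1$. We compute the cohomology of $\widetilde F$ with the \v Cech complex of the cover defined by $\mathcal A$. This complex is a direct sum of finite-dimensional complexes, one for each Laurent monomial $x^a$ of weight $\nu$. The monomial $x^a$ occurs in the term indexed by a nonempty subset $\mathcal A'\subset\mathcal A$ exactly when each $x_i$ with $a_i<0$ divides some element of $\mathcal A'$. By inclusion--exclusion, the Euler characteristic of its summand is
\[
\sum_{I\subset\{i:\,a_i<0\}}(-1)^{|I|}\sum_{\emptyset\ne\mathcal A'\subset\mathcal A_I}(-1)^{|\mathcal A'|-1},
\]
where $\mathcal A_I$ consists of the monomials in $\mathcal A$ involving no $x_i$ with $i\in I$.

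The inner sum is $1$ if $\mathcal A_I$ is nonempty and $0$ otherwise. Since $A_1$ generates $A$, the set $\mathcal A_I$ is nonempty exactly when $\xi$ lies in the cone spanned by the $\om_i$ with $i\notin I$. So the summand has Euler characteristic $\varepsilon_\xi(a)$. The total cohomology is finite-dimensional, hence almost all summands are exact. Adding over $a$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{t:roots}}
Let $\tau$ run over the list consisting of $\om_1,\ldots,\om_N$ and the roots. Attach the sign $\sigma_\tau=1$ to the $\om_i$ and $\sigma_\tau=-1$ to the roots. By \eqref{e:sep}, there is a constant $K$ such that for all $s\ge0$, $c>0$ and all $\tau$,
\begin{equation}\label{e:K}
\begin{aligned}
\Theta(\mu+s\chi-k\tau)&=0&&\text{if }k>K(s+1),\\
\Theta_{c\chi-k\tau}&=0&&\text{if }k>Kc .
\end{aligned}
\end{equation}
In particular the sum \eqref{e:mult} is finite.

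Theorem \ref{t:cayley} shows that $b_\mu\neq0$. It also shows that, for large $s$, every prime dividing the numerator of $b_\mu(s)$ is at most $K(s+1)$. Nagell \cite{Na} proved that if $g\in\ZZ[s]$ is irreducible of degree at least two, then the largest prime factor of $g(1)\cdots g(m)$, divided by $m$, tends to infinity. So $b_\mu$ has no such factor, and all its zeros are rational.

Now fix $c$ and write $b_\mu(s)=(s+c)^mg(s)$, with $g\in\QQ[s]$ and $g(-c)\ne0$. Consider
\[
R(t)=\sum_{1\le k\le K(c+1)}\ \sum_\tau\sigma_\tau\,\Theta\big(\mu-k\tau+t(c\chi-k\tau)\big).
\]
By Lemma \ref{l:ray}, there is an integer $t_0>0$ with $ct_0\in\ZZ$ such that $R(t)$ agrees with a polynomial $H(t)$ for all large $t\in t_0\ZZ$. By the same lemma and \eqref{e:K}, $H(0)$ is the sum \eqref{e:mult}.

By Dirichlet's theorem, $p=t+1$ is prime for infinitely many $t\in t_0\ZZ$. Take such a $t$ large, and put $s=ct$. Then $p$ is admissible, $g$ has $p$-integral coefficients, and $c$ and $g(-c)$ are $p$-adic units. Since $s+c=cp$, it follows that
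\[
v_p(b_\mu(s))=m .
\]
On the other hand, $K(s+1)\le K(c+1)p<p^2$. So \eqref{e:bmu} and \eqref{e:K} give
\[
v_p(b_\mu(s))=\sum_{1\le k\le K(c+1)}E_{kp}(\mu+s\chi).
\]
This sum is $R(t)$, because
\[
\mu+s\chi-kp\tau=\mu-k\tau+t(c\chi-k\tau).
\]
Thus $H(t)=m$ for infinitely many $t$. The polynomial $H$ is therefore constant, and $m=H(0)$. \qed

\subsection{Proof of Corollary \ref{c:den}}
After adding a multiple of $\chi$ to $\mu$, we may assume that the zero is $-c$ with $c>0$. The function $\Theta_\xi$ depends only on which cones spanned by subsets of the $\om_i$ contain $\xi$. Each such cone is a union of cones spanned by linearly independent subsets. Each independent subset extends to a basis of $\Lambda_V$ consisting of weights $\om_i$, and the coordinate functions of that basis are multiples of elements of $\mathcal B$. So for $\xi\in\Lambda_V$, the function $\Theta_\xi$ depends only on the signs of $\langle\xi,\eta\rangle$ for $\eta\in\mathcal B$. For $\xi\notin\Lambda_V$ it is zero.

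Suppose that $c\langle\chi,\eta\rangle\notin\ZZ$ for every $\eta\in\mathcal B$ with $\langle\chi,\eta\rangle\ne0$. Then a small change of $c$ alters none of the signs of $\langle c\chi-k\tau,\eta\rangle$. It does not affect whether $c\chi-k\tau\in\Lambda_V$ either, since $\chi\in\Lambda_V$. So \eqref{e:mult} is constant on the rational numbers near $c$. As $b_\mu$ has only finitely many zeros, this constant is zero. This contradicts the choice of $c$. \qed

\begin{remark}
For a quiver as in Remark \ref{r:quiver}, the $\om_i$ are differences of standard basis vectors. The cocharacters in $\mathcal B$ can then be chosen with entries $0$ and $1$. If $f$ has character $\prod_a\det_a^{\chi_a}$, the denominator of each zero therefore divides a nonzero integer $\sum_a\chi_a\gamma'_a$ with $0\le\gamma'_a\le\gamma_a$.
\end{remark}

\end{document}
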